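\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\epsilon}
\newcommand{\opton}{\mathrm{OPT}_{\mathrm{on}}}
\newcommand{\optfr}{\mathrm{OPT}_{\mathrm{fr}}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Hist}{\mathcal{H}}

\title{Adaptive Relaxations for Online Capacitated Resource Allocation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

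\begin{abstract}
In online capacitated resource allocation, resources arrive with random capacities and values, and each may serve several waiting users. Braun, Kesselheim, Pollner and Saberi gave a polynomial-time $0.5115$-approximation to the optimal online algorithm. We give a $0.732$-approximation, which also allows stochastic rewards. This exceeds the best ratio known even for unit capacities, $0.678$, and it exceeds what the LP of earlier work can certify. If all capacities are at least $c$, our ratio is $1-1/\sqrt{14c}-\eps$.

The main step is a polynomial-time approximation scheme for the best \emph{fractional online policy}, a relaxation of exponential size. The same method gives a $(1-1/\e-\eps)$-approximation for buyers with submodular valuations, which is optimal with value oracles, and a $(1-\eps)$-approximation for divisible items.
\end{abstract}

\section{Introduction}

We consider $n$ users who wait to be served by $T$ resources arriving in a known order. Each resource draws a capacity and a value for every user from a known distribution. We see the draw and must at once assign to the resource a set of available users that fits its capacity. The objective is the expected total value of the assignments. In the version with \emph{stochastic rewards}, an assignment succeeds only with a known probability, and a user whose assignment fails keeps waiting. Braun, Kesselheim, Pollner and Saberi~\cite{BKPS24} proposed this model for shared rides and for pages with several advertising slots.

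Against the optimum in hindsight, the best possible ratio is $1/2$~\cite{KS78,FGL15}. We instead compare with the best online algorithm of unlimited running time, whose expected welfare we denote by $\opton$. Approximating $\opton$ within some constant factor is PSPACE-hard, already for unit capacities~\cite{PPSW21}. For unit capacities, a sequence of papers raised the ratio from $0.51$~\cite{PPSW21} through $1-1/\e$~\cite{BDL22} and $0.652$~\cite{NSW25} to $0.678$~\cite{BDPSW25}. For general capacities, the best ratio we know of is the $0.5115$ of~\cite{BKPS24}. The difficulty identified there is that a large resource makes the availabilities of users positively correlated. This suggests a question.

\begin{quote}
\emph{Must larger capacities lead to weaker guarantees against the online optimum?}
\end{quote}

We obtain a guarantee that improves as the capacities grow, and that starts above the previous record for unit capacities.

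\begin{thm}\label{thm:main}
Fix $\eps>0$. Online capacitated allocation, with or without stochastic rewards, has a randomized polynomial-time online algorithm with expected welfare at least
\[
\Bigl(1-\frac1{\sqrt{14c}}-\eps\Bigr)\cdot\opton
\]
whenever all capacities are at least $c\ge1$. In particular, there is a polynomial-time $0.732$-approximation for arbitrary capacities.
\end{thm}

For $c=2,4,9$ the ratio exceeds $0.81$, $0.86$, $0.91$. The corresponding bounds in~\cite{BKPS24} stay below $0.514$. The degree of our polynomial is $O(\eps^{-6})$, so we make no claim of practicality.

\subsection{Our Techniques}

\paragraph{A relaxation that holds on every history.}
The algorithms cited above round an LP with one variable per user and resource type. Its supply constraints hold only on average over the past. We round a \emph{plan}: a fractional online policy that sees the history and respects every user's unit supply on every history. Conditioned on all arrivals, a plan is a fixed fractional allocation. The correlation caused by the arrivals then disappears from the rounding problem.

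\paragraph{Computing a plan in constantly many passes.}
A plan has exponentially many entries, but we need only those on the realized history. We average $K$ policies, which we call \emph{passes}. Pass $k$ responds to prices, and it estimates these prices by simulating the future of passes $1,\dots,k-1$. This takes polynomial time if $K$ is a constant.

Nested simulation of this kind is due to Cetin, Chen and Goldberg~\cite{CCG25} and Zhang and Jaillet~\cite{ZJ25}. The former also combine it with online rounding for matching in graphs of bounded degree. Their packing result allows correlated arrivals, but it assumes normalized rewards and sparse columns, and its error is an additive $\eps T$. We need a multiplicative error for arbitrary degrees and values, and we use two devices to get it. First, prices rise \emph{within} a pass, which removes the dependence of $K$ on degrees. Second, a small greedy \emph{reserve} assigns to each user a scale that bounds its marginal values. This removes the dependence on the range of values.

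\paragraph{Rounding: each user pays for its own variance.}
Available users propose fractional amounts, and pivotal sampling selects among the most valuable proposals. To preserve negative correlation we also discard some users who were not selected. Discarding is from~\cite{BDL22}, and pivotal sampling of a rescaled fractional solution is from~\cite{BDPSW25}. Our choice of scaling is different: a user proposes its target amount plus a surcharge proportional to the variance of its proposal. A mean--variance bound shows that the surcharges cover the expected overflow. An elementary inequality about partitions of $[0,1]$ shows that no user runs out of supply.

\subsection{What the Two Relaxations Can Certify}

The change of relaxation is necessary for Theorem~\ref{thm:main}. An example in~\cite{BKPS24} shows that $\opton$ can be $3/4$ of the value of their LP. We lower this figure below our ratio. Here $\gamma_{\mathrm E}$ is Euler's constant.

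\begin{prop}\label{prop:lp}
For every $c$, there are instances with all capacities at least $c$ on which the ratio of $\opton$ to the value of the LP of~\cite{BKPS24} tends to $1-\e^{-\gamma_{\mathrm E}}/2<0.72$.
\end{prop}

Let $\optfr$ be the value of the best plan. Relative to this benchmark, our loss of order $1/\sqrt c$ is optimal.

\begin{prop}\label{prop:gap}
There are instances with unit capacities and $\opton\le(2\sqrt2-2+o(1))\optfr$, and instances with all capacities equal to $c$ and $\opton\le(1-\Omega(1/\sqrt c))\optfr$.
\end{prop}

Thus for $c=1$ the worst ratio $\opton/\optfr$ lies between $0.732$ and $0.829$. We do not determine it.

\subsection{Interlude: Online Combinatorial Auctions}

One can view users as items and resources as buyers who value their best $c_t$ items. Braun et al.\ asked about more general valuations. For submodular buyers, Sun, Tang and Wang~\cite{STW26} obtained $1/2+\Omega(1)$ using demand oracles. We obtain the optimal constant for value oracles. Below, the distribution of each buyer is a list of valuations with their probabilities.

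\begin{thm}\label{thm:submod}
Fix $\eps>0$. For buyers with normalized monotone submodular valuations, there is a polynomial-time $(1-1/\e-\eps)$-approximation to the optimal online algorithm that uses only value oracles. No constant larger than $1-1/\e$ is achievable with polynomially many value queries.
\end{thm}

For divisible items, Oliveira, Singh and Singla~\cite{OSS26} gave a $2/3$-approximation and showed that exact optimization is \#P-hard. As they do, we assume that valuations can be evaluated and that concave functions can be maximized over boxes.

\begin{thm}\label{thm:div}
Fix $\eps>0$. For divisible items and normalized monotone concave valuations with diminishing returns, there is a polynomial-time $(1-\eps)$-approximation to the optimal online algorithm.
\end{thm}

\subsection{Additional Related Work}

Naor, Srinivasan and Wajc~\cite{NSW25} studied the online rounding of a fixed fractional matching. They achieved $0.652$ and proved an upper bound of $2\sqrt2-2$, whose example we adapt in Proposition~\ref{prop:gap}. Harris, Li, Raju and Valieva~\cite{HLRV26} achieved $0.68$. These schemes give a guarantee for every edge, whereas ours looks at the values and guarantees their total. Teng and Yang~\cite{TY26} recently showed that approximating the online optimum is APX-hard even for i.i.d.\ arrivals.

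Our passes resemble the multi-pass streaming algorithm of Kapralov~\cite{Kap13}, and our backlogs are virtual queues in the sense of Neely~\cite{Nee10}. For submodular buyers we use continuous greedy~\cite{Von08} with a distorted objective, as in~\cite{Fel21}.

\subsection{Paper Organization}

Section~\ref{sec:prelim} defines plans. Section~\ref{sec:alg} gives the rounding algorithm, and Section~\ref{sec:analysis} analyzes it. Section~\ref{sec:plan} shows how to compute a near-optimal plan, and Section~\ref{sec:conclusion} discusses what remains open. Appendix~\ref{app:examples} proves the two propositions. Appendix~\ref{app:auctions} derives Theorems~\ref{thm:submod} and~\ref{thm:div}.

\section{Formal Problem Statement and Preliminaries}\label{sec:prelim}

\paragraph{Problem definition.}
In round $t\in[T]$ the resource has type $J_t=j\in[m]$ with probability $p_{t,j}$, independently of other rounds. A type specifies an integer capacity $c_{t,j}\ge c$, values $v_{i,t,j}\ge0$ and success probabilities $q_{i,t,j}$. These numbers form the input, whose size is $|\mathcal I|$. We omit the index $j$ when we mean the realized type.

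After seeing $J_t$, the algorithm picks a set $I_t$ of at most $c_t$ available users. Each $i\in I_t$ succeeds independently with probability $q_{i,t}$, in which case we earn $v_{i,t}$ and $i$ becomes unavailable. A resource that does not show up is a type with zero values and any capacity. We assume $q_{i,t,j}>0$, since a pair with $q=0$ can be given $v=0$ and $q=1$. Put $w_{i,t,j}=q_{i,t,j}v_{i,t,j}$.

We give \emph{every} pair $(i,t)$ a coin $Q_{i,t}\in\{0,1\}$ with mean $q_{i,t}$, revealed at the end of round $t$. For $i\in I_t$ it indicates success, and for $i\notin I_t$ the algorithm flips it itself. The joint distribution is the same as if nature flipped all coins, independently given the types, and we take that view.

\paragraph{The adaptive relaxation.}
The value of a fractional bundle $x\in[0,1]^n$ to type $j$ is
\begin{equation}\label{eq:phi}
\Phi_{t,j}(x)=\max\Bigl\{\sum_i w_{i,t,j}b_i:\ 0\le b\le x,\ \sum_i b_i\le c_{t,j}\Bigr\}
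=\int_0^\infty\min\Bigl\{c_{t,j},\sum_{i:\,w_{i,t,j}>\theta}x_i\Bigr\}\,d\theta .
\end{equation}
The equality holds because the maximum is attained greedily.

\begin{defn}
A \emph{plan} is a sequence of vectors $x_t\in[0,1]^n$, where $x_t$ depends only on $J_1,\dots,J_t$, the coins of earlier rounds and private random bits, such that always
\begin{equation}\label{eq:plan}
x_{i,t}+\sum_{t'<t}Q_{i,t'}x_{i,t'}\le1\qquad\text{for all }i,t.
\end{equation}
Its value is $\val(x)=\E\sum_t\Phi_t(x_t)$, and $\optfr$ is the supremum of $\val(x)$ over all plans.
\end{defn}

\begin{obs}\label{obs:relax}
$\optfr\ge\opton$.
\end{obs}
\begin{proof}
The indicator vectors of the sets $I_t$ of an online algorithm form a plan. Given $J_t$, the coins of round $t$ are independent of $I_t$. So the expected welfare is $\E\sum_t\sum_{i\in I_t}w_{i,t}$, which is the value of this plan.
\end{proof}

Plans make sense for other functions $\Phi_{t,j}$ as well. Call $\Phi:[0,1]^n\to\mathbb R_{\ge0}$ \emph{regular} if $\Phi(0)=0$, it is nondecreasing and concave in each coordinate, and it has \emph{diminishing returns}:
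\[
\Phi(x+d)-\Phi(x)\ge\Phi(y+d)-\Phi(y)\qquad\text{whenever }x\le y,\ d\ge0,\ y+d\le\mathbf 1 .
\]
The integral in~\eqref{eq:phi} shows that this function is regular and concave. Another regular function is the \emph{multilinear extension} of a normalized monotone submodular function $f$. Its value at $x$ is $\E f(S)$, where $S$ contains each $i$ independently with probability $x_i$. Section~\ref{sec:plan} proves the following.

\begin{thm}\label{thm:plan}
Suppose that all $\Phi_{t,j}$ are regular, and let $1/\eps\ge8$ be an integer. In time $(|\mathcal I|/\eps)^{O(\eps^{-6})}$ one can produce online a plan $x$ such that
\begin{enumerate}
\item[(i)] $\val(x)\ge(1-O(\eps))\optfr$, if all $\Phi_{t,j}$ are concave;
\item[(ii)] $\val(x)\ge(1-1/\e-O(\eps))\optfr$, if all $\Phi_{t,j}$ are multilinear extensions of monotone submodular functions.
\end{enumerate}
\end{thm}

\subsection{Pivotal Sampling}

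We use the following standard rounding procedure.

\begin{thm}[\cite{Sri01}]\label{thm:ps}
Given $b\in[0,1]^n$ and an integer $k\ge\sum_ib_i$, one can sample in polynomial time a set $\mathsf{PS}(b)$ of at most $k$ indices such that $\Pr[i\in\mathsf{PS}(b)]=b_i$ for all $i$, and $\Pr[i,i'\notin\mathsf{PS}(b)]\le(1-b_i)(1-b_{i'})$ for all $i\ne i'$.
\end{thm}

\section{The Algorithm: Rounding a Plan}\label{sec:alg}

Let $x$ be a plan. We replace each $x_t$ by a maximizer in~\eqref{eq:phi}. This only decreases coordinates, so it preserves~\eqref{eq:plan}, and it leaves the value unchanged. We may therefore assume
\begin{equation}\label{eq:reduced}
\sum_ix_{i,t}\le c_t\qquad\text{and}\qquad\Phi_t(x_t)=\sum_iw_{i,t}x_{i,t}.
\end{equation}
Define
\[
\gamma=1-\frac1{\sqrt{14c}},\qquad C=\frac72(1-\gamma),\qquad g(u,s)=s-C\,\frac{s^2u}{1-u}.
\]
The constants are chosen so that
\begin{equation}\label{eq:constants}
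1-\tfrac27C=\gamma\qquad\text{and}\qquad4c(1-\gamma)=1/C .
\end{equation}

The algorithm maintains a set of \emph{live} users, all of whom are available. The number $u_{i,t}$ will be the probability that $i$ is no longer live in round $t$, conditioned on the trajectory of the plan. The proposal of user $i$ will have conditional mean $s=s_{i,t}$ and variance $s^2u/(1-u)$, where $u=u_{i,t}$. So $g(u,s)$ is the mean less a charge for the variance.

\begin{algorithm}[H]
\caption{Rounding a plan $x$}\label{alg:round}
\begin{algorithmic}[1]
\State All users are live, and $u_{i,1}\gets0$ for all $i$
\For{$t=1,\dots,T$}
\State Observe $J_t$ and obtain $x_t$
\State For each $i$, find $s_{i,t}\in[0,1-u_{i,t})$ with $g(u_{i,t},s_{i,t})=\gamma x_{i,t}$ \label{line:step}
\State $h_{i,t}\gets s_{i,t}/(1-u_{i,t})$; \ $b_{i,t}\gets h_{i,t}$ if $i$ is live, and $b_{i,t}\gets0$ otherwise
\State Let $b'_t\le b_t$ attain the maximum that defines $\Phi_t(b_t)$
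\State Allocate $I_t\gets\mathsf{PS}(b'_t)$ and mark its members
\State Mark each $i\notin I_t$ independently with probability $(b_{i,t}-b'_{i,t})/(1-b'_{i,t})$
\State Obtain the coins; marked users with $Q_{i,t}=1$ cease to be live
\State $u_{i,t+1}\gets u_{i,t}+Q_{i,t}s_{i,t}$ for all $i$
\EndFor
\end{algorithmic}
\end{algorithm}

That Line~\ref{line:step} has a solution follows from the next inequality, which we prove in Section~\ref{sec:partition}.

\begin{lemma}\label{lem:partition}
If $0=u_0\le u_1\le\dots\le u_{k-1}<u_k=1$, then
\[
\sum_{\ell=0}^{k-1}(u_{\ell+1}-u_\ell)^2\,\frac{u_\ell}{1-u_\ell}<\frac27 .
\]
\end{lemma}

\begin{lemma}\label{lem:welldefined}
Algorithm~\ref{alg:round} is well-defined, and it allocates at most $c_t$ users in round $t$, all of them available.
\end{lemma}
\begin{proof}
Fix $i$, and suppose Line~\ref{line:step} succeeded before round $t$, so that $u:=u_{i,t}<1$. The earlier steps $s_{i,t'}$ with $Q_{i,t'}=1$, followed by a last step of length $1-u$, partition $[0,1]$. Summing $g$ over these steps and using Lemma~\ref{lem:partition} gives
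\[
\gamma\sum_{t'<t}Q_{i,t'}x_{i,t'}+g(u,1-u)>1-\tfrac27C=\gamma .
\]
By~\eqref{eq:plan}, $g(u,1-u)>\gamma x_{i,t}$. Since $g(u,0)=0$, continuity provides $s_{i,t}$.\footnote{We treat square roots as exact. In finite precision, scale the plan by $1-\eps$ and use bisection to get $\gamma x_{i,t}\le g(u_{i,t},s_{i,t})\le\gamma x_{i,t}+\gamma\eps/T$. This proof needs only the upper bound, and Lemma~\ref{lem:oneround} needs only the lower bound.}

The capacity bound follows from Theorem~\ref{thm:ps}. Only live users are allocated, and a user who is allocated successfully ceases to be live.
\end{proof}

\section{Analysis of the Rounding}\label{sec:analysis}

\begin{thm}\label{thm:round}
For every plan $x$, Algorithm~\ref{alg:round} has expected welfare at least $\gamma\cdot\val(x)$.
\end{thm}

Theorem~\ref{thm:main} follows from this, Theorem~\ref{thm:plan}(i) and Observation~\ref{obs:relax}, after rescaling $\eps$. Note that $1-1/\sqrt{14}>0.7327$.

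\paragraph{Notation.}
Let $\omega$ consist of all types, all coins and the private bits of the plan. It is independent of the random bits of the rounding, and it determines all $x_{i,t}$, $u_{i,t}$, $s_{i,t}$ and $h_{i,t}$. We write $\Pr_\omega$, $\E_\omega$ and $\Var_\omega$ for conditioning on $\omega$. Let $F_{i,t}$ be the event that $i$ is live at the start of round $t$.

\subsection{Conditional Negative Correlation}

\begin{lemma}\label{lem:corr}
For all $t$ and $i\ne i'$,
\[
\Pr\nolimits_\omega[F_{i,t}]=1-u_{i,t}\qquad\text{and}\qquad\Pr\nolimits_\omega[F_{i,t}\wedge F_{i',t}]\le(1-u_{i,t})(1-u_{i',t}).
\]
\end{lemma}
\begin{proof}
We use induction on $t$; the case $t=1$ is clear. Condition also on the set of live users. A live user $i$ stays unmarked with probability
\[
(1-b'_{i,t})\cdot\frac{1-b_{i,t}}{1-b'_{i,t}}=1-h_{i,t}.
\]
By Theorem~\ref{thm:ps}, two live users both stay unmarked with probability at most $(1-h_{i,t})(1-h_{i',t})$. Hence $i$ stays live with probability $1-Q_{i,t}h_{i,t}$, and a pair stays live with probability at most the product of these numbers. These numbers depend only on $\omega$, and $(1-u_{i,t})(1-Q_{i,t}h_{i,t})=1-u_{i,t+1}$.
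\end{proof}

\subsection{The Value of One Round implies Theorem~\ref{thm:round}}

\begin{lemma}\label{lem:oneround}
For every $t$ and $S\subseteq[n]$, we have $\E_\omega\min\{c_t,\sum_{i\in S}b_{i,t}\}\ge\gamma\sum_{i\in S}x_{i,t}$.
\end{lemma}
\begin{proof}
Put $X=\sum_{i\in S}b_{i,t}$ and $G=\gamma\sum_{i\in S}x_{i,t}$. By Lemma~\ref{lem:corr} and Line~\ref{line:step},
\[
\mu:=\E_\omega X=\sum_{i\in S}s_{i,t},\qquad
\Var_\omega X\le\sum_{i\in S}\frac{s_{i,t}^2\,u_{i,t}}{1-u_{i,t}}\le\frac{\mu-G}{C}.
\]
In particular $\mu\ge G$. By~\eqref{eq:reduced} we have $c_t-G\ge(1-\gamma)c$, so~\eqref{eq:constants} gives
\[
\Var_\omega X\le4(c_t-G)(\mu-G)=(c_t+\mu-2G)^2-(c_t-\mu)^2 .
\]
That is, $\E_\omega(X-c_t)^2\le(c_t+\mu-2G)^2$. As in Scarf's bound~\cite{Sca58}, Cauchy--Schwarz now yields
\[
\E_\omega\min\{c_t,X\}=\tfrac12\bigl(c_t+\mu-\E_\omega|X-c_t|\bigr)\ge G.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
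Given $J_t$, the coins of round $t$ are independent of $I_t$. So the expected welfare in round $t$ is
\[
\E\sum_{i\in I_t}w_{i,t}=\E\sum_iw_{i,t}b'_{i,t}=\E\,\Phi_t(b_t).
\]
Apply Lemma~\ref{lem:oneround} to the sets $\{i:w_{i,t}>\theta\}$ and integrate over $\theta$. By~\eqref{eq:phi} and~\eqref{eq:reduced}, we obtain $\E_\omega\Phi_t(b_t)\ge\gamma\Phi_t(x_t)$. Now average over $\omega$ and sum over $t$.
\end{proof}

\subsection{Bounding the Surcharges: Proof of Lemma~\ref{lem:partition}}\label{sec:partition}

Call $W(u,v)=(v-u)^2u/(1-u)$ the cost of the step from $u$ to $v$. Define
\[
V(u)=\begin{cases}\frac9{32}-\frac12\bigl(u-\frac14\bigr)^2,&0\le u\le\frac12,\\[2pt] u(1-u),&\frac12\le u\le1.\end{cases}
\]
The two formulas agree at $1/2$. We claim that
\begin{equation}\label{eq:bellman}
D:=V(u)-V(v)-W(u,v)\ge0\qquad\text{if }u<1,\ u\le v\le1,\text{ and either }u\ge\tfrac14\text{ or }v\ge\tfrac12 .
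\end{equation}
There are three cases.
\begin{itemize}
\item If $u\ge\frac12$, then $D=(v-u)(2u-1)\frac{1-v}{1-u}\ge0$.
\item If $u\le\frac12\le v$, then $D=\frac{1-2u}{1-u}\bigl(v-\frac{1+u}2\bigr)^2\ge0$.
\item If $\frac14\le u\le v\le\frac12$, then $D=\frac{v-u}2\bigl(u+v-\frac12-\frac{2u(v-u)}{1-u}\bigr)$. The last factor is affine in $v$. It equals $2u-\frac12\ge0$ at $v=u$, and $\frac{u^2}{1-u}\ge0$ at $v=\frac12$.
\end{itemize}

Let $u$ be the last point of the partition below $1/4$, and let $v\ge1/4$ be the next point. By~\eqref{eq:bellman} and $V(1)=0$, the steps from $u$ onwards cost at most $W(u,v)+V(v)$. If $v\ge1/2$, this is at most $V(u)\le9/32$. Otherwise it is given by a concave quadratic in $v$, which we maximize over all real $v$. In both cases,
\[
W(u,v)+V(v)\le\frac9{32}+\frac{u(\frac14-u)^2}{1-3u}<\frac9{32}+\frac{1-16u^2}{224}.
\]
For $u<1/4$ the strict inequality is equivalent to $44u^2-13u+1>0$, which holds since $13^2<4\cdot44$.

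An earlier step from $u_\ell$ to $u_\ell+d$ costs at most $\frac43u_\ell d^2$. Moreover $6u_\ell d^2\le(u_\ell+d)^3-u_\ell^3$, because $3u_\ell^2-3u_\ell d+d^2\ge0$. So the earlier steps cost at most $\frac29u^3\le\frac{16u^2}{224}$ together. The total is less than $\frac9{32}+\frac1{224}=\frac27$. \qed

\section{Computing a Plan by Simulation}\label{sec:plan}

We now prove Theorem~\ref{thm:plan}. Until Section~\ref{sec:precision} we assume that the functions $\Phi_{t,j}$ can be evaluated exactly, and in case~(i) that $\Phi_{t,j}$ minus a linear function can be maximized exactly over a box. For~\eqref{eq:phi} both tasks are linear programs.

Our intermediate solutions may violate~\eqref{eq:plan}, and we repair them by truncation. For a nonnegative sequence $z$ and a budget $\beta$, define $z'=\cut_\beta(z)$ online by
\[
z'_{i,t}=\min\Bigl\{z_{i,t},\ \beta-\sum_{t'<t}Q_{i,t'}z'_{i,t'}\Bigr\}.
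\]
Then $z'$ satisfies~\eqref{eq:plan} with right-hand side $\beta$. By induction on $t$,
\begin{equation}\label{eq:cut}
\sum_tQ_{i,t}(z_{i,t}-z'_{i,t})=\Bigl(\sum_tQ_{i,t}z_{i,t}-\beta\Bigr)^+ .
\end{equation}

\subsection{The Reserve}

We set aside an $\eps$-fraction of every user for a non-adaptive allocation $a$. Its purpose is to bound the marginal values that remain.

\begin{lemma}\label{lem:reserve}
One can compute in polynomial time numbers $a_{i,t,j}\in[0,\eps^2]$, $\pi_i\ge0$ and $d_{i,t,j}\ge0$ with the following properties, where $a'=\cut_\eps(a)$ and $M_i=\pi_i+\sum_tQ_{i,t}d_{i,t}$.
\begin{enumerate}
\item[(a)] At any point $y\ge a_{t,j}$, raising coordinate $i$ by $s$ raises $\Phi_{t,j}$ by at most $s\,q_{i,t,j}(\pi_i+d_{i,t,j})$.
\item[(b)] $\E\sum_t\bigl(\Phi_t(a_t)-\Phi_t(a'_t)\bigr)\le8\eps\optfr$.
\item[(c)] $\sum_i\E M_i\le4\eps^{-2}\optfr$.
\end{enumerate}
\end{lemma}
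\begin{proof}
Start from $a=0$ and let $\delta=\eps^2/T$. Placing a \emph{chip} on a triple $(i,t,j)$ raises $a_{i,t,j}$ by $\delta$. The \emph{gain} of the chip is the resulting increase of $\Phi_{t,j}(a_{t,j})$, and its \emph{density} is the gain divided by $\delta q_{i,t,j}$. The \emph{mass} of user $i$ is
\[
\sum_{t,j}p_{t,j}q_{i,t,j}a_{i,t,j}=\E\sum_tQ_{i,t}a_{i,t}.
\]

In the greedy phase, a triple is eligible if it has fewer than $T$ chips and its user has mass less than $\eps^2$. While an eligible triple exists, place a chip of the largest density on one. Call a triple \emph{full} if it has $T$ chips at the end of this phase. Then place one extra chip on every triple that is not full. Now $a\le\eps^2$, and each user has mass at most $\eps^2+\delta+T\delta\le3\eps^2$.

Let $\Gamma_{i,t,j}$ be the total gain of the chips on a triple, and let
\[
R=\sum_{i,t,j}p_{t,j}\Gamma_{i,t,j}=\E\sum_t\Phi_t(a_t).
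\]
If the mass of $i$ reached $\eps^2$ in the greedy phase, let $\pi_i$ be the smallest density of its greedy chips. Otherwise let $\pi_i=0$. Let $d_{i,t,j}=\Gamma_{i,t,j}/(\eps^2q_{i,t,j})$ for full triples, and $d_{i,t,j}=0$ for the others.

(a) By regularity, the slope of $\Phi_{t,j}$ in coordinate $i$ beyond $a_{t,j}$ is at most $q_{i,t,j}$ times the density of any chip on $(i,t,j)$. On a full triple the average density is $d_{i,t,j}$. If the triple is not full, then its user reached mass $\eps^2$, and the triple was eligible when the chip defining $\pi_i$ was chosen. By diminishing returns, its extra chip has density at most $\pi_i$.

(b) If $a'_{i,t}<a_{i,t}$, then $\sum_{t'<t}Q_{i,t'}a_{i,t'}>\eps-\eps^2$. The latter event is independent of $J_t$. By Markov's inequality its probability is at most $3\eps/(1-\eps)\le4\eps$. By monotonicity and diminishing returns, $\Phi_t(a'_t)$ is at least the sum of $\Gamma_{i,t}$ over the users with $a'_{i,t}=a_{i,t}$. Therefore $\val(a')\ge(1-4\eps)R$. Since $a'$ is a plan and $\eps\le1/8$, we get $R\le2\optfr$. The expected loss is at most $4\eps R\le8\eps\optfr$.

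(c) A chip of density at least $\pi_i$ contributes to $R$ at least $\pi_i$ times the mass it adds. Hence $\eps^2\sum_i\pi_i\le R$. Also $\eps^2\sum_{i,t,j}p_{t,j}q_{i,t,j}d_{i,t,j}\le R$. Add these bounds and use $R\le2\optfr$.
\end{proof}

\subsection{Passes and Prices}

Let $\eta=\eps^3$ and $K=\eta^{-2}$. For $z\in[0,1]^n$ put
\[
\Psi_t(z)=\Phi_t\bigl(a_t+(1-\eps)z\bigr).
\]
In round $t$, passes $k=1,\dots,K$ choose vectors $z^k_t\in[0,1]^n$, in this order. Define the \emph{load}, the \emph{backlog} and the \emph{pressure} of user $i$ by
\[
L_i^k=\sum_tQ_{i,t}z^k_{i,t},\qquad
B_i^k=(B_i^{k-1}+L_i^k-1)^+,\qquad
P^k_{i,t}=\eta\Bigl(B_i^{k-1}+\sum_{t'<t}Q_{i,t'}z^k_{i,t'}\Bigr),
\]
with $B_i^0=0$. The pressure lies in $[0,\eta KT]$. It depends on the past of pass $k$, and on the whole trajectory of the passes before $k$, including their future.

Let $\Hist^k_t$ be everything known just before pass $k$ acts in round $t$. The \emph{price} of user $i$ is
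\[
\lambda^k_{i,t}=\E\bigl[M_i\,Q_{i,t}\,P^k_{i,t}\bigm|\Hist^k_t\bigr].
\]
Pass $k$ forms an estimate $\hat\lambda^k_t$ of the price vector, as described below. It then acts as follows, where $\bar z^k_t=\frac1K\sum_{l\le k}z^l_t$.
\begin{itemize}
\item \emph{Case (i).} Let $z^k_t$ maximize $\Psi_t(z)-\hat\lambda^k_t\cdot z$ over $[0,1]^n$.
\item \emph{Case (ii).} Let $\theta_k=(1+1/K)^{k-1-K}$. Start at $y=\bar z^{k-1}_t$ and scan the users in order. If $\theta_k\,\partial_i\Psi_t(y)\ge\hat\lambda^k_{i,t}$, set $z^k_{i,t}=1$ and add $1/K$ to $y_i$. Otherwise set $z^k_{i,t}=0$.
\end{itemize}
With $\bar z=\bar z^K$ and $z'=\cut_1(\bar z)$, the output is
\[
x=a'+(1-\eps)z' .
\]
This is a plan, because its two parts satisfy~\eqref{eq:plan} with right-hand sides $\eps$ and $1-\eps$.

\paragraph{Estimating prices.}
Rare types may dominate $M_i$, so we sample each of them separately. Write $M_i=\sum_Em_E\mathbf 1_E$. Here $E$ ranges over the sure event, with $m_E=\pi_i$, and over the events $\{J_{t'}=j,\ Q_{i,t'}=1\}$, with $m_E=d_{i,t',j}$. Then
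\[
\lambda^k_{i,t}=\sum_Em_E\,\Pr[E\mid\Hist^k_t]\cdot\E\bigl[Q_{i,t}P^k_{i,t}\bigm|\Hist^k_t,E\bigr].
\]
The probabilities are known explicitly, and terms of probability zero are omitted. We replace each conditional expectation by an average of $N=K^2T^4$ independent samples. To draw a sample, generate the remaining types and coins conditioned on $E$, and continue passes $1,\dots,k-1$ from their current state to the end, with fresh random bits. Each average has standard deviation at most $\eta KT/\sqrt N=\eta/T$. Hence
\begin{equation}\label{eq:error}
\E\bigl|\hat\lambda^k_{i,t}-\lambda^k_{i,t}\bigr|\le\frac\eta T\,\E M_i .
\end{equation}

\paragraph{Running time.}
No pass looks at the decisions or the random bits of a later pass, so the recursion is well-founded. Let $\tau_k$ bound the time needed to run passes $1,\dots,k$ from any state to the end. Pass $k$ calls the earlier passes at most $nT(Tm+1)N$ times. Thus $\tau_k\le\poly(|\mathcal I|/\eps)\cdot(1+\tau_{k-1})$, and $\tau_K\le(|\mathcal I|/\eps)^{O(K)}$.

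\subsection{The Value of the Plan}

Fix any plan $x^*$. By fixing its private bits in the best way, we may assume that it uses none. We show that the passes beat $x^*$, up to the desired factor, by a margin equal to the extra price they pay. We then show that this margin covers the truncation.

\begin{lemma}\label{lem:local}
Let $\rho=1-\eps$ in case (i), and $\rho=(1-\eps)(1-1/\e-1/K)$ in case (ii). In every round,
\[
\Psi_t(\bar z_t)\ge\rho\,\Phi_t(x^*_t)+\frac1K\sum_k\hat\lambda^k_t\cdot(z^k_t-x^*_t).
\]
\end{lemma}
\begin{proof}
We omit the index $t$. In case (i), the choice of $z^k$ gives $\Psi(z^k)\ge\Psi(x^*)+\hat\lambda^k\cdot(z^k-x^*)$. Average over $k$. By concavity and monotonicity, $\Psi(\bar z)\ge\frac1K\sum_k\Psi(z^k)$ and $\Psi(x^*)\ge(1-\eps)\Phi(x^*)$.

In case (ii), let $y^i$ be the current point when pass $k$ scans user $i$. The function $\Psi$ is affine in each coordinate, and its partial derivatives are nonincreasing. So
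\[
K\theta_k\bigl(\Psi(\bar z^k)-\Psi(\bar z^{k-1})\bigr)-\hat\lambda^k\cdot z^k
=\sum_i\bigl(\theta_k\partial_i\Psi(y^i)-\hat\lambda^k_i\bigr)^+
\ge\theta_k\,x^*\cdot\nabla\Psi(\bar z^k)-\hat\lambda^k\cdot x^* .
\]
For any $y$, regularity gives $\Phi(x^*)\le\Phi(\max\{x^*,y\})\le\Phi(y)+x^*\cdot\nabla\Phi(y)$. Taking $y=a+(1-\eps)\bar z^k$, we find
\[
x^*\cdot\nabla\Psi(\bar z^k)\ge(1-\eps)\Phi(x^*)-\Psi(\bar z^k).
\]
Since $\theta_{k+1}=(1+1/K)\theta_k$, the two displays combine to
\[
\theta_{k+1}\Psi(\bar z^k)-\theta_k\Psi(\bar z^{k-1})\ge(\theta_{k+1}-\theta_k)(1-\eps)\Phi(x^*)+\tfrac1K\hat\lambda^k\cdot(z^k-x^*).
\]
Sum over $k$, and use $\Psi(0)\ge0$, $\theta_{K+1}=1$ and $\theta_1\le1/\e+1/K$.
\end{proof}

The next lemma is the reason that $K$ does not depend on the instance. Let
\[
O_i=\Bigl(\sum_tQ_{i,t}\bar z_{i,t}-1\Bigr)^+
\]
be the overflow of user $i$.

\begin{lemma}\label{lem:backlog}
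For every user $i$ and every outcome of all randomness,
\[
\frac1K\sum_{k,t}Q_{i,t}P^k_{i,t}\bigl(z^k_{i,t}-x^*_{i,t}\bigr)\ge O_i-3\eta .
\]
\end{lemma}
\begin{proof}
We omit the index $i$. The numbers $Q_tz^k_t$ lie in $[0,1]$, so the sum of their squares is at most $L^k$. Also $\sum_tQ_tx^*_t\le1$ by~\eqref{eq:plan}. Hence
\[
\sum_tQ_tP^k_tz^k_t\ge\eta\Bigl(B^{k-1}L^k+\frac{(L^k)^2-L^k}2\Bigr),\qquad
\sum_tQ_tP^k_tx^*_t\le\eta\bigl(B^{k-1}+L^k\bigr).
\]
The difference of the two sums is at least
\[
\frac\eta2\Bigl((B^{k-1}+L^k-1)^2-(B^{k-1})^2-L^k-1\Bigr)\ge\frac\eta2\Bigl((B^k)^2-(B^{k-1})^2-L^k-1\Bigr).
\]
Put $\beta=B^K/K$. The recursion for the backlog gives $\sum_kL^k\le K+B^K$, and so $\beta\ge O$. Sum over $k$ and divide by $K=\eta^{-2}$. The left-hand side of the lemma is then at least
\[
\frac{\beta^2}{2\eta}-\frac{\eta\beta}2-\eta\ \ge\ \beta-\frac\eta2\Bigl(1+\frac\eta2\Bigr)^2-\eta\ \ge\ O-3\eta.\qedhere
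\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plan}]
The difference $z^k_{i,t}-x^*_{i,t}$ is determined by $\Hist^k_t$ and the fresh bits that pass $k$ uses in round $t$. Given $\Hist^k_t$, these bits are independent of $M_iQ_{i,t}P^k_{i,t}$. Therefore
\[
\E\bigl[\lambda^k_{i,t}(z^k_{i,t}-x^*_{i,t})\bigr]=\E\bigl[M_iQ_{i,t}P^k_{i,t}(z^k_{i,t}-x^*_{i,t})\bigr].
\]
Sum Lemma~\ref{lem:local} over $t$ and take expectations. Replace $\hat\lambda$ by $\lambda$, which costs at most $\eta\sum_i\E M_i$ by~\eqref{eq:error}. Then apply Lemma~\ref{lem:backlog}, multiplied by $M_i\ge0$. This gives
\begin{equation}\label{eq:margin}
\E\sum_t\Psi_t(\bar z_t)\ge\rho\val(x^*)+\sum_i\E[M_iO_i]-4\eta\sum_i\E M_i .
\end{equation}

Next we bound the loss from truncation, using Lemma~\ref{lem:reserve}(a). Since $\bar z_t$ and $z'_t$ are fixed before the coins of round $t$ are flipped, we may replace $q_{i,t}$ by $Q_{i,t}$ inside the expectation. When $Q_{i,t}=1$ we have $\pi_i+d_{i,t}\le M_i$. With~\eqref{eq:cut},
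\begin{equation}\label{eq:loss}
\E\sum_t\bigl(\Psi_t(\bar z_t)-\Psi_t(z'_t)\bigr)
\le\E\sum_{i,t}Q_{i,t}(\pi_i+d_{i,t})(\bar z_{i,t}-z'_{i,t})\le\sum_i\E[M_iO_i].
\end{equation}

Finally, diminishing returns give $\Phi_t(x_t)\ge\Psi_t(z'_t)-\bigl(\Phi_t(a_t)-\Phi_t(a'_t)\bigr)$. Combining this with~\eqref{eq:margin}, \eqref{eq:loss} and Lemma~\ref{lem:reserve}(b,c), we get
\[
\val(x)\ge\rho\val(x^*)-16\eps\optfr-8\eps\optfr .
\]
Taking the supremum over $x^*$ completes the proof.
\end{proof}

\subsection{Approximate Evaluation}\label{sec:precision}

This subsection is needed only for Theorems~\ref{thm:submod} and~\ref{thm:div}, where all $q_{i,t,j}=1$. Suppose that each value, partial derivative and maximization involving $\Phi_{t,j}$ has additive error at most $\xi\,\Phi_{t,j}(\mathbf 1)$. Define $\pi_i$ and $d_{i,t,j}$ from the estimated gains, raised to $0$ if negative. The output is still a plan, and the following changes occur.
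\begin{itemize}
\item The slope in Lemma~\ref{lem:reserve}(a) grows by $O(\xi/\delta)\,\Phi_{t,j}(\mathbf 1)$.
\item The bound in Lemma~\ref{lem:reserve}(c) grows by $O(\xi nT\eps^{-2})\sum_{t,j}p_{t,j}\Phi_{t,j}(\mathbf 1)$.
\item Lemma~\ref{lem:local} loses $O(\xi n)\,\Phi_t(\mathbf 1)$.
\end{itemize}
Giving all users to a single fixed round is a plan, so $\sum_{t,j}p_{t,j}\Phi_{t,j}(\mathbf 1)\le T\optfr$. Thus an inverse polynomial $\xi$ makes the total additional loss at most $\eps\optfr$.

For a multilinear extension, values and partial derivatives are means of random variables in $[0,\Phi_{t,j}(\mathbf 1)]$ that can be sampled with a value oracle. Polynomially many samples give accuracy $\xi$ for all estimates in the reserve with probability $1-\eps$. They also give accuracy $\xi$ in expectation for each estimate in the passes, which suffices because the error in Lemma~\ref{lem:local} is additive.

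\section{Conclusion and Future Directions}\label{sec:conclusion}

The best fractional online policy can be approximated arbitrarily well in polynomial time. In our algorithm, essentially all of the loss therefore comes from rounding. This gives the optimal ratio for submodular buyers with value oracles, an approximation scheme for divisible items, and the ratio $1-1/\sqrt{14c}-\eps$ for capacitated allocation.

The main open question is whether plans can be rounded with ratio $2\sqrt2-2$, which would match Proposition~\ref{prop:gap}. We have not achieved this, and pairwise negative correlation alone does not appear to reach beyond $3/4$. Consider three users who have each spent $2/3$ of their supply and are each asked for $1/3$ by a unit-capacity resource. A rounding with ratio $3/4$ leaves each of them available with probability at most $1/2$. Three pairwise independent events of probability $1/2$ can all fail with probability $1/4$.

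It would also be valuable to have a version of Theorem~\ref{thm:plan} in which the degree of the polynomial does not depend on $\eps$.

\appendix

\section{Examples Bounding the Relaxations}\label{app:examples}

In both examples all success probabilities equal $1$.

\begin{proof}[Proof of Proposition~\ref{prop:lp}]
Suppose resource $t$ shows up with probability $p_t$. The LP of~\cite{BKPS24} maximizes $\sum_{i,t}v_{i,t}x_{i,t}$ subject to
\[
\sum_ix_{i,t}\le p_tc_t,\qquad 0\le x_{i,t}\le p_t\Bigl(1-\sum_{t'<t}x_{i,t'}\Bigr).
\]
Take $cN$ users and $N$ rounds, with all values equal to $1$. In round $t$, put $k=N-t+1$, and let a resource of capacity $ck$ show up with probability $1/k$. The solution $x_{i,t}=1/N$ is feasible, so the LP has value $cN$.

On the other hand, $\opton=cN\cdot\E\min\{1,Z_N\}$. Here $Z_N=\frac1N\sum_kkX_k$, and the $X_k$ are independent indicators with means $1/k$. For $s\ge0$,
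\[
\E\,\e^{-sZ_N}=\prod_{k=1}^N\Bigl(1-\frac{1-\e^{-sk/N}}k\Bigr)\longrightarrow\exp\Bigl(-\int_0^1\frac{1-\e^{-sy}}y\,dy\Bigr).
\]
The limit is the Laplace transform of the Dickman distribution, whose density on $[0,1]$ is the constant $\e^{-\gamma_{\mathrm E}}$ \cite[Chapter~4]{ABT03}. Hence $\E\min\{1,Z_N\}\to1-\e^{-\gamma_{\mathrm E}}/2=0.7192\ldots$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Take $2cN$ users and $N+1$ resources of capacity $c$. Each of the first $N$ resources has value $1$ for its own group of $2c$ users. The last has value $\alpha N$ for each user in a uniformly random set of size $2c$. All other values are $0$. Assigning $1/2$ to every pair of positive value is a plan, so $\optfr\ge(1+\alpha)cN$.

Some optimal online algorithm is deterministic and allocates only pairs of positive value. Say it allocates $\theta cN$ users in the first $N$ rounds, where $\theta\in[0,1]$. The number of available users valued by the last resource is hypergeometric. Letting $N\to\infty$,
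\[
\frac{\opton}{cN}\le\max_{\theta\in[0,1]}\Bigl(\theta+\frac\alpha c\,\E\min\bigl\{c,\mathrm{Bin}(2c,1-\theta/2)\bigr\}\Bigr)+o(1).
\]
For $c=1$ the expression in parentheses is $\theta+\alpha(1-\theta^2/4)\le\alpha+1/\alpha$. With $\alpha=1+\sqrt2$, the ratio to $1+\alpha$ is $2\sqrt2-2$.

For large $c$ take $\alpha=1$. If $\theta\le1-1/\sqrt c$, the first term falls short of $1$ by at least $1/\sqrt c$. Otherwise the binomial has mean at most $c+\sqrt c$ and variance $\Theta(c)$. By the central limit theorem, the second term then falls short of $1$ by $\Omega(1/\sqrt c)$.
\end{proof}

\section{Deferred Proofs}\label{app:auctions}

\begin{proof}[Proof of Theorem~\ref{thm:submod}]
Let $\Phi_{t,j}$ be the multilinear extension of the valuation of type $j$, and let all $q_{i,t,j}=1$. The bundles of an online algorithm form a plan of the same value, so $\optfr\ge\opton$.

Take the plan $x$ of Theorem~\ref{thm:plan}(ii). Give each remaining item $i$ to buyer $t$ independently with probability $x_{i,t}/(1-\sum_{t'<t}x_{i,t'})$, where $0/0=0$. Conditioned on the trajectory of the plan, the items evolve independently, and buyer $t$ receives item $i$ with probability $x_{i,t}$. So the expected welfare is exactly $\val(x)$. Rescaling $\eps$ gives the first claim.

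With deterministic valuations, $\opton$ is the optimum of the offline submodular welfare problem. For that problem, any constant ratio above $1-1/\e$ requires exponentially many value queries~\cite{MSV08}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:div}]
Let $\Phi_{t,j}$ be the valuation of type $j$, and let all $q_{i,t,j}=1$. Plans are then exactly the online algorithms for divisible items. The claim is Theorem~\ref{thm:plan}(i), after rescaling $\eps$.
\end{proof}

\end{document}
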